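\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand\E{\mathbb{E}}
\newcommand\R{\mathbb{R}}
\newcommand\HH{\mathbb{H}}
\newcommand\cC{\mathcal{C}}
\newcommand\cO{\mathcal{O}}
\newcommand\cT{\mathcal{T}}
\newcommand\eps{\epsilon}
\newcommand\ip[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\trd}{trd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Does low correlation give a better approximation\\ for {\sc sparsest cut}?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

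\begin{abstract}
We show that the Arora--Rao--Vazirani relaxation for uniform {\sc sparsest cut} keeps a nearly maximal integrality gap when almost all pairs of vectors are required to be orthogonal. For every $\eps>0$ there are $n$-vertex graphs with a solution in which each vector is orthogonal to all but $n^\eps$ others, and whose value is below the sparsest cut by a factor $\Omega(\sqrt{\eps\log n}/(\log\log n)^2)$. More generally, with $n/r$ in place of $n^\eps$ the gap is $\Omega(\sqrt{\log (n/r)}/(\log\log (n/r))^2)$. This is optimal up to the denominator.

Low correlation is the property that conditioning and column selection extract from the Lasserre hierarchy. Our result shows that no rounding based on this property and the triangle inequality can improve the exponent in $\sqrt{\log n}$, even in time $2^{n^{0.99}}$. The same limit holds for the spectral small-set expander flows of Arora, Ge and Sinop.

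The graphs come from arithmetic quotients of a product of many hyperbolic planes.
\end{abstract}

\section{Introduction}

This paper concerns the main proposal for improving the $O(\sqrt{\log n})$-approximation of Arora, Rao and Vazirani~\cite{ARV} for (uniform) {\sc sparsest cut}. The proposal has two steps. The first solves many levels of the Lasserre hierarchy and conditions on some vertices, as in Barak, Raghavendra and Steurer~\cite{BRS} or Guruswami and Sinop~\cite{GS}. This either finds a good cut or leaves a vector solution with low global correlation. The second step is to round such a solution with a loss smaller than $\sqrt{\log n}$.

Steurer~\cite{Ste} made a conjecture that would carry out the second step with constant loss in time $2^{n^\eps}$. Arora, Ge and Sinop~\cite{AGS} showed that low correlation cannot occur when small sets expand sufficiently more than the sparsest cut, and asked whether their ideas lead to a better approximation in general. Manurangsi and Trevisan~\cite{MT} obtained the ratio $O(\sqrt{\log(n/r)})$ in time $2^{O(r)}\mathrm{poly}(n)$, which is $o(\sqrt{\log n})$ only when $r=n^{1-o(1)}$.

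In the second step these works use two facts about the vectors: they satisfy the $\ell_2^2$ triangle inequality, and they have low correlation. We show that these two facts cannot give much more, whichever rounding is used. We construct solutions in which every vector is \emph{exactly} orthogonal to all but $n/r$ others, and whose integrality gap is
\[
\Omega\left(\frac{\sqrt{\log (n/r)}}{(\log\log (n/r))^2}\right)
\]
(Theorem~\ref{thm:main}). Thus the gap is $(\log n)^{1/2-o(1)}$ at correlation $n^{-0.99}$, and it can be an arbitrarily large constant at correlation $O(1/n)$. The rounding of~\cite{MT} applies to such solutions, so the bound is tight up to its denominator over the whole range of $r$.

The result is not a lower bound for the Lasserre hierarchy itself, since we do not extend our vectors to higher levels. It shows that a better analysis must use more about the conditioned solution than the two facts above.

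\paragraph{Comparison with existing work.}
Integrality gaps for uniform {\sc sparsest cut} were found by Devanur, Khot, Saket and Vishnoi~\cite{DKSV} and improved by Kane and Meka~\cite{KM}. A recent preprint of OpenAI~\cite{OAI} obtains $\sqrt{\log n}/(\log\log n)^3$. Its vectors reproduce Euclidean distance on a cube of dimension $O(\log n)$. They are therefore strongly correlated, which is the case handled by the first step above. A companion preprint~\cite{OAIhard} gives NP-hardness for every constant factor. The exponent of that reduction may depend on the factor, so it leaves room for algorithms running in time $2^{n^\eps}$.

For weakly correlated vectors, Ebrahimnejad and Oveis Gharan~\cite{EO} refuted Steurer's conjecture. Their vectors have no two large sets at squared distance more than $(\log n)^{-1/4+o(1)}$. This limits rounding by well-separated sets. But their metric lies in $\ell_1$, so it has no integrality gap and does not limit other roundings. A gap is the stronger obstruction, because well-separated sets would yield a sparse cut.

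\paragraph{Small-set expander flows.}
In~\cite{AGS} a multicommodity flow serves as a certificate when the $r$th eigenvalue of its demand graph exceeds the sparsest cut, and it is suggested that such flows may exist more widely than is proved there. In our graphs this eigenvalue falls short by a factor $(\log n)^{1/2-o(1)}$ for every routable flow, even for $r=n^{0.99}$. We deduce that the factor $\sqrt{\log n}$ in the local expansion condition of~\cite{AGS} is nearly necessary for the flows to exist (Section~\ref{sec:flows}).

\paragraph{Techniques.}
Our local gadget follows~\cite{OAI}. Three ideas are taken from there: rounding one space in many random charts, adding Fourier components with reciprocal amplitudes, and repairing triangle inequalities by an integral over scales. We replace the cube by a compact quotient of a product of $D$ hyperbolic planes. Selberg's eigenvalue bound holds in each of the $D$ factors, and this gives a Cheeger constant $\Omega(\sqrt D)$ however large the volume is. The space also carries a Lipschitz family of unit vectors that become orthogonal at bounded distance in any factor. We rebuild the gadget so that it needs no linear structure and preserves this orthogonality.

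\section{Preliminaries and Background}

Logarithms are natural, and $c,C$ denote positive absolute constants that may change from line to line.

\subsection{Sparsity and Vector Solutions}

Let $G$ have $n$ vertices and capacities $c_{uv}\ge0$. As in~\cite{AGS}, the \emph{sparsity} of a set is $\phi(S)=\frac{n\cdot E(S,\bar S)}{|S||\bar S|}$, and $\phi_{sparsest}$ is its minimum. The \emph{value} of a family of vectors $U=(U_u)$ is
\[
\val(U)=\frac{\sum_{u<v}c_{uv}\|U_u-U_v\|^2}{\frac1n\sum_{u<v}\|U_u-U_v\|^2}.
\]
The ARV relaxation minimizes the value subject to the triangle inequalities for squared distances. These say that $\ip{U_u-U_v}{U_w-U_v}\ge0$ for all $u,v,w$.

\begin{definition}
An \emph{$r$-orthogonal solution} is a family of unit vectors that satisfies the triangle inequalities, and in which each vector is orthogonal to all but at most $n/r$ of the vectors.
\end{definition}

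Such a solution has $\E_{u,v}|\ip{U_u}{U_v}|\le 1/r$. Its Gram matrix has trace $n$ and operator norm at most $n/r$. So a subspace of dimension $t$ captures at most a $t/r$ fraction of $\sum_u\|U_u\|^2$, and column selection~\cite{GS} needs $\Omega(r)$ columns.

\subsection{Arithmetic Quotients}

Let $\HH$ be the hyperbolic plane and let $D$ be a sufficiently large power of two. We give $\HH^D$ the product Riemannian metric. We also write $d_\infty(x,y)=\max_i d_{\HH}(x_i,y_i)$. On a quotient of $\HH^D$ this means the minimum over lifts.

Let $K$ be the maximal real subfield of the $4D$-th cyclotomic field. It is totally real of degree $D$, with discriminant $d_K\le(4D)^D$. Let $\mathcal Q$ be the quaternion algebra over $K$ ramified at exactly two places, a prime $\mathfrak p$ above $2$ and a prime $\mathfrak p'$ above $3$. It is a division algebra that splits at all real places. Fix a maximal order $\cO$. Its group $\cO^1$ of elements of reduced norm one embeds in $\mathrm{SL}_2(\R)^D$. Put
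\[
\Gamma(q)=\{\gamma\in\cO^1:\gamma-1\in q\cO\},\qquad M(q)=\Gamma(q)\backslash\HH^D .
\]
We use two classical results and no other deep input.

\begin{theorem}\label{thm:cited}
\begin{enumerate}
\item \textup{(\cite{Bor}; \cite[Chapters 38--39]{Voi})} The group $\cO^1$ is discrete, and $\cO^1\backslash\HH^D$ is compact with volume at most $C^D\zeta_K(2)\,d_K^{3/2}\,N(\mathfrak p)N(\mathfrak p')$.
\item \textup{(\cite{JL,GJ})} For every $q$ and $i$, the Laplacian of the $i$th factor has spectrum in $[3/16,\infty)$ on the functions of mean zero in $L^2(M(q))$.
\end{enumerate}
\end{theorem}

The second item is Selberg's bound for congruence groups over number fields. The Jacquet--Langlands correspondence transfers nonconstant joint eigenfunctions to cusp forms on $\mathrm{GL}_2$, and the Gelbart--Jacquet bound applies to those at every real place. See the introduction of~\cite{KS} for an account.

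\section{Proof via Arithmetic Manifolds}

\begin{theorem}[Main]\label{thm:main}
For every $\alpha\ge2$ and $r\ge2$ there is a connected regular weighted graph with
\[
n\le r\cdot\exp(C\alpha^2\log^4\alpha)
\]
vertices that has an $r$-orthogonal solution $U$ with $\phi_{sparsest}\ge\alpha\cdot\val(U)$.
\end{theorem}

\begin{corollary}\label{cor:main}
For every $0<\eps\le 1/2$ there are arbitrarily large graphs with an $n^{1-\eps}$-orthogonal solution $U$ such that
\[
\phi_{sparsest}\ge \frac{c\sqrt{\eps\log n}}{(\log\log n)^2}\,\val(U).
\]
\end{corollary}
\begin{proof}
Take $r=\exp(C\alpha^2\log^4\alpha/\eps)$ with $\alpha$ large. Then $r\le n\le r^{1+\eps}$. Hence $r\ge n^{1-\eps}$ and $\eps\log n=\Theta(\alpha^2\log^4\alpha)$.
\end{proof}

\subsection{Overview of the proof}

We cut a manifold $M=M(q)$ into tiny cells along level sets of random functions. We do this in many independent ways, called \emph{charts}. The cells are the vertices of the graph. Edges join neighboring cells of one chart, and also overlapping cells of different charts.

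A cheap cut must look nearly the same in all charts. In most charts the walls are nearly perpendicular to its boundary, so the boundary has to be built as a staircase. Together with the Cheeger inequality of $M$, this makes every balanced cut cost about $\sqrt D$. Vectors can avoid the staircase and pay only $O(\log D)$. Each vector has a tensor factor supported near its cell, which gives the orthogonality.

All parameters are fixed powers of $D$:
\begin{equation}\label{eq:params}
m=D^9,\qquad \sigma=D^{-5},\qquad \tau=1/T=D^{-7},\qquad \eta=D^{-13},\qquad s=D^{-30}.
\end{equation}

\subsection{The manifold}

Write $M_0=M(16)$.

\begin{lemma}\label{lem:covers}
Every $\gamma\ne1$ in $\Gamma(16)$ satisfies $d_\infty(x,\gamma x)>10$ for all $x\in\HH^D$. Also $\vol(M_0)\le D^{CD}$. For every $r\ge2$, some $M(q)$ covers $M_0$ with degree between $r$ and $16^Dr$.
\end{lemma}
\begin{proof}
Write $\gamma=1+16\beta$ with $0\ne\beta\in\cO$. From $\nrd\gamma=1$ we get $\trd\gamma=2-256\nrd\beta$. As $\mathcal Q$ is a division algebra, $\nrd\beta$ is a nonzero algebraic integer. So one of its conjugates has absolute value at least $1$. In that factor $\gamma$ has trace at least $254$ in absolute value. It therefore moves every point by at least $2\operatorname{arccosh}127>10$.

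The volume bound follows from Theorem~\ref{thm:cited}, since $\zeta_K(2)\le\zeta(2)^D$, $N(\mathfrak p)N(\mathfrak p')\le6^D$ and $[\cO^1:\Gamma(16)]\le16^{4D}$. Finally, the infinite groups $\Gamma(16)\supset\Gamma(32)\supset\cdots$ have trivial intersection. Each has index at most $|\cO/2\cO|=16^D$ in the previous one.
\end{proof}

Fix such a cover $\pi:M\to M_0$. Random points of $M$ are uniform unless we say otherwise.

\begin{lemma}[Cheeger inequality]\label{lem:cheeger}
Every Lipschitz $f:M\to\R$ satisfies
\[
\E_{x,y}|f(x)-f(y)|\le\frac{C}{\sqrt D}\,\E\|\nabla f\|.
\]
\end{lemma}
\begin{proof}
Fix $t_1,\dots,t_D\ge0$ with $\sum t_i^2=1$. Let $\xi$ be a tangent vector at a random point $x$ whose $i$th component has length $t_i$ and an independent uniform direction. The law of $(x,\xi)$ is invariant under the geodesic flow. Put $\mathcal Af(x)=\E_\xi f(\exp_x\xi)$.

The space $L^2(M)$ has an orthonormal basis of joint eigenfunctions of the $D$ Laplacians. By Theorem~\ref{thm:cited}, the eigenvalues of a nonconstant one can be written as $s_i(1-s_i)$ with $\frac12\le\operatorname{Re}s_i\le\frac34$. By the integral formula for spherical functions on $\HH$, the operator $\mathcal A$ multiplies it by $\prod_i\E_\vartheta\, p_{t_i}(\vartheta)^{s_i}$. Here $\vartheta$ is a uniform angle and $p_t(\vartheta)=(\cosh t-\sinh t\cos\vartheta)^{-1}$ is the Poisson kernel, which has mean one. For $t\le1$, H\"older's inequality gives
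\[
|\E\, p_t^{s_i}|\le(\E\sqrt{p_t})^{1/2}=\Big(1-\tfrac12\E(\sqrt{p_t}-1)^2\Big)^{1/2}\le e^{-ct^2}.
\]
So $\mathcal A$ has norm at most $e^{-c}$ on functions of mean zero. For an indicator function $f$ this yields
\[
\E|f(x)-f(\exp_x\xi)|=2\ip{f}{f-\mathcal Af}\ge(1-e^{-c})\,\E_{x,y}|f(x)-f(y)|.
\]
Integrating over level sets extends the inequality between the outer terms to all bounded $f$. For Lipschitz $f$ the left side is at most $\E|df(\xi)|$, by invariance under the flow. Now average over $(t_i)$ so that $\xi$ is a uniform unit vector. Then $\E|df(\xi)|\le\E\|\nabla f\|/\sqrt{2D}$.
\end{proof}

\paragraph{Local unit vectors.}
Fix a smooth $b:\HH\times\HH\to[0,\infty)$ that depends only on distance, vanishes at distance $\ge1/2$, and has $\int b(x,y)^2dy=1$. For $x\in M$, take the function $y\mapsto\prod_ib(x_i,y_i)$ around a lift of $x$ and project it to $M$. By Lemma~\ref{lem:covers} this gives a unit vector $v_x\in L^2(M,\vol)$. Put
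\[
\kappa(x,y)=\ip{v_x}{v_y}\in[0,1],\qquad\rho(x,y)=\|v_x-v_y\|\in[0,\sqrt2].
\]
We use the same notation on $M_0$. Lemma~\ref{lem:covers} also gives
\begin{equation}\label{eq:local}
\kappa(x,y)=0\ \text{ if } d_\infty(x,y)\ge1,\qquad
\kappa(x,y)=\kappa(\pi x,\pi y)\ \text{ if } d_\infty(x,y)\le2 .
\end{equation}

\paragraph{Smoothing.}
Fix a smooth probability kernel $\chi_1$ on $\HH$ that depends only on distance, vanishes at distance $\ge\sigma$, and has $\int\|\nabla\chi_1\|\le C/\sigma$. Let $P$ be the averaging operator on $M$ with kernel $\chi(p,y)=\prod_i\chi_1(p_i,y_i)$. For Lipschitz $f$,
\begin{equation}\label{eq:smooth}
\E|f-Pf|\le\sigma\sqrt D\,\E\|\nabla f\|,\qquad \E\|\nabla Pf\|\le\frac{CD}{\sigma}\,\E|f|.
\end{equation}
The first bound uses invariance under the geodesic flow, as above. The second follows by differentiating the kernel.

For a unit tangent vector $\xi$ at $p$, consider the one-parameter group of isometries of $\HH^D$ that translates each factor along the geodesic with initial velocity $\xi_i$. Let $X_\xi$ be the vector field near $p$ that generates it. Since $P$ commutes with isometries,
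\begin{equation}\label{eq:killing}
d(Pf)(\xi)=\int\chi(p,y)\,df(X_\xi(y))\,dy .
\end{equation}

\subsection{Charts and vertices}

Define
\[
\psi(t)=\int_1^T\sin(\omega t)\,\frac{d\omega}{\omega},\qquad h(t)=\int_1^Te^{-\omega^2(1-t)}\,d\omega .
\]
The function $\psi$ is $T$-Lipschitz. Also $|\psi|\le2$, since $\psi$ is a difference of two sine integrals of the same sign.

A chart $a\in[D^3]$ consists of $m$ smooth functions $g_{a,1},\dots,g_{a,m}$ on $M_0$. For a shift $\theta\in[0,s)$, the \emph{label} of $x$ in this chart is
\[
z_a(x,\theta)=\Big(s\big\lfloor (g_{a,i}(x)+\theta)/s\big\rfloor\Big)_{i\le m}.
\]
The next lemma is proved in Appendix~\ref{app:charts} by taking Gaussian projections of $v_x$.

\begin{lemma}\label{lem:charts}
There are charts and a finite $D^{-60}$-dense set $N\subset M_0$ with the following properties.
\begin{enumerate}
\item Everywhere $\|\nabla g_{a,i}\|\le CD$. For almost every $x$, the fractional parts of the numbers $g_{a,i}(x)/s$ are distinct and nonzero.
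\item For every $p$ and every unit vector $\xi$ at $p$, at least half of the charts $a$ satisfy
\[
|dg_{a,i}(X_\xi(y))|\le C\sqrt{\log D}\quad\text{for all $i$ and all $y$ with } d_\infty(p,y)\le\sigma .
\]
\item For all $a,i$ and $x,y,w\in N$, we have $|g_{a,i}(y)-g_{a,i}(x)|\le D\rho(x,y)$. Moreover,
\[
\frac1m\sum_i\big(g_{a,i}(y)-g_{a,i}(x)\big)\,\psi\big(g_{a,i}(w)-g_{a,i}(x)\big)
\]
is within $D^{-3}\rho(x,y)$ of $h(\kappa(x,w))\ip{v_y-v_x}{v_w-v_x}$.
\item Each $z_a$ takes at most $D^{CD}$ values. For all $x,y\in M_0$ and all $\theta,\theta'$,
\[
\rho(x,y)\le \frac Cm\big(\|z_a(x,\theta)-z_a(y,\theta')\|_1+sD^3\big).
\]
\end{enumerate}
\end{lemma}

Let $V_0$ be the set of pairs $(a,z)$ such that $z$ is a value of $z_a$. Thus $|V_0|\le D^{CD}$. For each pair choose a point that has this label for some shift, and call the nearest point of $N$ its \emph{representative}.

A \emph{vertex} $A$ is a pair $(a,z_A)\in V_0$ together with a lift $x_A\in M$ of its representative. Let $V$ be the set of vertices. We regard the $g_{a,i}$ as functions on $M$ through $\pi$. The rounding errors satisfy
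\[
e_{A,i}:=z_{A,i}-g_{a,i}(x_A)\in[-2s,2s].
\]

Given $x\in M$, $a$ and $\theta$, item 4 and \eqref{eq:local} show that there is a unique vertex $A=A(x,a,\theta)$ with pair $(a,z_a(\pi x,\theta))$ and $d_\infty(x,x_A)<1$. It satisfies
\begin{equation}\label{eq:near}
\rho(x,x_A)\le Cs .
\end{equation}

Write $\kappa_{AB}=\kappa(x_A,x_B)$ and $\rho_{AB}=\rho(x_A,x_B)$. Call $A$ and $B$ \emph{comparable} if they are in the same chart and $\kappa_{AB}>0$. Put $\ell_{AB}=\|z_A-z_B\|_1/m$ in that case, and $\ell_{AB}=\infty$ otherwise. Distinct comparable vertices have distinct labels, by Lemma~\ref{lem:covers}. For such vertices item 4 gives
\begin{equation}\label{eq:ell}
\ell_{AB}\ge s/m,\qquad \rho_{AB}\le CD^3\ell_{AB},\qquad\rho_{AB}\le C(\ell_{AB}+s).
\end{equation}

\section{The Vector Solution}

\begin{proposition}\label{prop:vectors}
There are unit vectors $(U_A)_{A\in V}$ that satisfy the triangle inequalities, such that:
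\begin{enumerate}
\item $\ip{U_A}{U_B}=0$ whenever $\kappa_{AB}=0$;
\item $\|U_A-U_B\|^2\le C(\rho_{AB}+\tau)$ for all $A,B$;
\item $\|U_A-U_B\|^2\le C(s/m)\log D$ whenever $\ell_{AB}=s/m$.
\end{enumerate}
\end{proposition}

We first build vectors $W_A$ that almost satisfy the triangle inequalities, and then repair them.

The function $k(t)=\int_0^t u\,h(u)\,du$ has a power series with nonnegative coefficients, and $k(0)=0$. So there are vectors $\Psi_x$ with $\ip{\Psi_x}{\Psi_y}=k(\kappa(x,y))$. We have $k(1)\ge c$, and $|k''|\le2T^3$ on $[0,1]$. Also
\begin{equation}\label{eq:kprime}
-\frac{d}{d\rho}\,k(1-\rho^2/2)=(1-\rho^2/2)\int_\rho^{T\rho}e^{-t^2/2}\,dt .
\end{equation}

In the space $L^2([1,T],d\omega/\omega;\R^2)$ put
\[
\zeta_{a,i}(x)=\big(\cos\omega g_{a,i}(x),\ \sin\omega g_{a,i}(x)\big),\qquad
\zeta^\perp_{a,i}(x)=\big(-\sin\omega g_{a,i}(x),\ \cos\omega g_{a,i}(x)\big).
\]
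Both have squared norm $\log T$, and $\ip{\zeta^\perp_{a,i}(x)}{\zeta_{a,i}(w)}=\psi(g_{a,i}(w)-g_{a,i}(x))$. For a point $x$, and for a vertex $A$ in chart $a$, define
\[
Y_x=v_x\otimes\bigoplus_{a',i}\zeta_{a',i}(x),\qquad
Z_A=v_{x_A}\otimes\bigoplus_{i}\frac{e_{A,i}}{m}\,\zeta^\perp_{a,i}(x_A).
\]
They lie in the same space, with $Z_A$ zero in the blocks of the other charts. Set
\[
W_A=\Psi_{x_A}\oplus\big(\eta Y_{x_A}+\eta^{-1}Z_A\big).
\]
The norm of $Y_x$ does not depend on $x$. By \eqref{eq:params},
\begin{equation}\label{eq:norms}
\|Y_x\|^2\le D^{13},\qquad\|Z_A\|\le s,\qquad\eta^{-2}\|Z_A\|^2\le s/m .
\end{equation}
The term that matters is the cross term
\begin{equation}\label{eq:cross}
\ip{Z_A}{Y_w}=\frac{\kappa(x_A,w)}{m}\sum_ie_{A,i}\,\psi\big(g_{a,i}(w)-g_{a,i}(x_A)\big)\in[-4s,4s].
\end{equation}
To first order it replaces the position of a vertex by its label, as the next lemma shows.

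\begin{lemma}\label{lem:profile}
For comparable $A,B$ and every vertex $A'$, we have $|\ip{W_B-W_A}{W_{A'}}|\le C\ell_{AB}$.
\end{lemma}
\begin{proof}
Assume $A\ne B$. Write $x,y,w$ for $x_A,x_B,x_{A'}$, and put $\rho=\rho_{AB}$ and $\ell=\ell_{AB}$. The inner product equals
\[
I+\eta^2\ip{Y_y-Y_x}{Y_w}+\ip{Y_y-Y_x}{Z_{A'}}+\eta^{-2}\ip{Z_B-Z_A}{Z_{A'}},
\]
where
\[
I=k(\kappa(y,w))-k(\kappa(x,w))+\ip{Z_B-Z_A}{Y_w}.
\]
By Lemma~\ref{lem:charts}(3) and \eqref{eq:ell},
\[
\|Y_y-Y_x\|\le(1+TD)\rho\,\|Y_x\|\le CD^{11}\ell\,\|Y_x\|.
\]
With \eqref{eq:norms} and $\ell\ge s/m$, this shows that the three terms after $I$ are $O(\ell)$.

Suppose first that $\ell\ge s$. The right side of \eqref{eq:kprime} is bounded, so $|k(\kappa(y,w))-k(\kappa(x,w))|\le C\rho$. Hence $|I|\le C\rho+8s\le C\ell$.

Now suppose $\ell<s$, so that $\rho\le Cs$. Let $a$ be the chart of $A$ and $B$. Put $\kappa=\kappa(x,w)$ and $\psi_i=\psi(g_{a,i}(w)-g_{a,i}(x))$. Taylor's theorem and the identity $\ip{v_y-v_x}{v_x}=-\rho^2/2$ give
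\begin{align*}
k(\kappa(y,w))-k(\kappa)&=\kappa\, h(\kappa)\ip{v_y-v_x}{v_w-v_x}+O(T^3\rho^2)\\
&=\frac{\kappa}{m}\sum_i\big(g_{a,i}(y)-g_{a,i}(x)\big)\psi_i+O(T^3\rho^2+D^{-3}\rho).
\end{align*}
The second line is trivial if $\kappa=0$. Otherwise $x,y,w$ are pairwise within $d_\infty$-distance $2$, and it follows from \eqref{eq:local} and Lemma~\ref{lem:charts}(3). Next, \eqref{eq:cross} gives
\[
\ip{Z_B-Z_A}{Y_w}=\frac\kappa m\sum_i(e_{B,i}-e_{A,i})\psi_i+O(sTD\rho).
\]
Adding the two estimates cancels the values of $g_{a,i}$, and leaves
\[
I=\frac\kappa m\sum_i(z_{B,i}-z_{A,i})\psi_i+O(D^{-3}\rho).
\]
The first term is at most $2\ell$ in absolute value. The second is $O(\ell)$ by \eqref{eq:ell}.
\end{proof}

\begin{lemma}\label{lem:angle}
There is an absolute constant $C_1$ such that all vertices $A,B,A'$ satisfy
\[
\ip{W_A-W_B}{W_{A'}-W_B}\ge-C_1\min\{\tau,\ell_{AB},\ell_{A'B}\}.
\]
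Moreover $\|W_A-W_B\|^2\le C(\rho_{AB}+\tau)$.
\end{lemma}
\begin{proof}
The bounds by $\ell_{AB}$ and $\ell_{A'B}$ follow from Lemma~\ref{lem:profile}. For the bound by $\tau$, let
\[
\Lambda(\rho)=\int_0^\rho(1-u^2/2)\int_u^\infty e^{-t^2/2}\,dt\,du .
\]
This function is concave and increasing on $[0,\sqrt2]$, so $\Lambda(\rho_{AB})$ satisfies the triangle inequality. By \eqref{eq:kprime}, $k(1)-k(1-\rho^2/2)$ differs from $\Lambda(\rho)$ by at most $\int_0^\infty\int_{Tu}^\infty e^{-t^2/2}\,dt\,du=\tau$. Together with \eqref{eq:norms} and \eqref{eq:cross}, this gives
\[
\ip{W_A}{W_B}=k(1)-\Lambda(\rho_{AB})+O(\tau).
\]
Both remaining claims follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vectors}]
We use the repair kernel of~\cite{OAI}, multiplied by $\kappa$ to keep it local. For $0<t\le\tau$ put $E_{AB}=e^{-\ell_{AB}/t}$ and $H_{AB}=\kappa_{AB}E_{AB}$. The matrix $H$ is positive semidefinite. Indeed it is the entrywise product of three such matrices: $\kappa_{AB}$, the indicator of being in the same chart, and $\exp(-\|z_A-z_B\|_1/(mt))$. We claim that
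\begin{equation}\label{eq:slack}
1+H_{AA'}-H_{AB}-H_{A'B}\ge\tfrac34(1-E_{AB})(1-E_{A'B}).
\end{equation}
This is clear if $B$ is incomparable with $A$ or with $A'$. Otherwise $H_{AA'}\ge\kappa_{AA'}E_{AB}E_{A'B}$. Decomposing along $v_{x_B}$ gives $\kappa_{AA'}\ge\kappa_{AB}\kappa_{A'B}-\rho_{AB}\rho_{A'B}$. So the left side of \eqref{eq:slack} is at least
\[
(1-H_{AB})(1-H_{A'B})-(\rho_{AB}E_{AB})(\rho_{A'B}E_{A'B}).
\]
By \eqref{eq:ell} and $ue^{-u}\le1-e^{-u}$, we have
\[
\rho_{AB}E_{AB}\le CD^3t\,(1-E_{AB})\le\tfrac12(1-E_{AB}),
\]
and likewise for $A'$. This proves \eqref{eq:slack}.

Let $R_A$ be vectors with Gram matrix $\int_0^\tau H\,dt$. Integrating \eqref{eq:slack} gives
\[
\ip{R_A-R_B}{R_{A'}-R_B}\ge\tfrac14\min\{\tau,\ell_{AB},\ell_{A'B}\}.
\]
By Lemma~\ref{lem:angle}, the vectors $W_A\oplus2\sqrt{C_1}R_A$ satisfy the triangle inequalities. Since $\ip{Z_A}{Y_{x_A}}=0$, their squared norms differ only through the term $\eta^{-2}\|Z_A\|^2\le s/m$. Equalize the norms by giving each vector a private coordinate of squared length at most $s/m$. This preserves the triangle inequalities. The common squared norm is at least $k(1)\ge c$. Normalize to obtain $U_A$.

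Item 1 holds because every inner product above vanishes with $\kappa_{AB}$. Item 2 follows from Lemma~\ref{lem:angle} and $\|R_A\|^2=\tau$. For item 3 let $\ell=\ell_{AB}=s/m$. Lemma~\ref{lem:profile} gives $\|W_A-W_B\|^2\le C\ell$, and
\[
\|R_A-R_B\|^2\le\tau\rho_{AB}^2+2\int_0^\tau\min\{1,\ell/t\}\,dt\le C\ell\log D.\qedhere
\]
\end{proof}

\section{Expansion of the Graph}

\subsection{The capacities}

Fix a chart $a$ and a point $x\in M$ whose fractional parts are as in Lemma~\ref{lem:charts}(1). As $\theta$ runs through $[0,s)$, each coordinate of the label increases exactly once, and no two increase together. Let $A_i^-$ and $A_i^+$ be the values of $A(x,a,\theta)$ just before and just after coordinate $i$ increases. By \eqref{eq:near} they are comparable, and their $\ell$-distance is $s/m$. For $f:V\to\{0,1\}$ put
\[
J_a(x)=\frac1s\sum_{i=1}^m|f(A_i^+)-f(A_i^-)|.
\]
Below $x,a,a',\theta,\theta'$ are independent and uniform, and $\nu$ is the law of $A(x,a,\theta)$. Define
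\begin{align*}
\cC_1(f)&=\E\,J_a(x),\\
\cC_2(f)&=\E\,|f(A(x,a,\theta))-f(A(x,a',\theta'))|,\\
\cC_3(f)&=\frac1{|V|}\sum_{A\in V}\E_{B\sim\nu}|f(A)-f(B)|.
\end{align*}
The sum $\cC=\cC_1+D^6\cC_2+\cC_3$ has the form $\sum c_{AB}|f(A)-f(B)|$ with $c_{AB}\ge0$. These are our capacities. By Proposition~\ref{prop:vectors} and \eqref{eq:near},
\begin{equation}\label{eq:cost}
\sum c_{AB}\|U_A-U_B\|^2\le C\log D+CD^6\tau+4\le C\log D .
\end{equation}

\begin{lemma}\label{lem:sound}
Every $f:V\to\{0,1\}$ satisfies
\[
\E_{A,B\sim\nu}|f(A)-f(B)|\le C\sqrt{\frac{\log D}{D}}\,\big(\cC_1(f)+D^6\cC_2(f)\big).
\]
\end{lemma}
\begin{proof}
Put $F_a(x)=\E_\theta f(A(x,a,\theta))$ and $F=\E_aF_a$. By convexity,
\begin{equation}\label{eq:agree}
\E|F_a(x)-F(x)|\le\E|f(A(x,a,\theta))-F(x)|\le\cC_2(f).
\end{equation}
Locally a vertex is determined by its label. Moving $x$ by a small distance $\delta$ changes the label for at most a $CDm\delta/s$ fraction of the shifts. So $F_a$ is Lipschitz.

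The fraction of shifts for which coordinate $i$ has already increased is the fractional part of $g_{a,i}(x)/s$. Hence, almost everywhere,
\begin{equation}\label{eq:grad}
dF_a=\frac1s\sum_i\big(f(A_i^+)-f(A_i^-)\big)\,dg_{a,i}.
\end{equation}
In particular $\|\nabla F_a\|\le CDJ_a$, and \eqref{eq:smooth} gives $\E|F-PF|\le CD^{-3}\cC_1(f)$.

Fix $p\in M$ and a unit vector $\xi$ at $p$ in the direction of $\nabla PF(p)$. For every chart $a$ given by Lemma~\ref{lem:charts}(2), formulas \eqref{eq:killing} and \eqref{eq:grad} show that
\[
\|\nabla PF(p)\|\le C\sqrt{\log D}\,(PJ_a)(p)+\|\nabla P(F-F_a)(p)\|.
\]
The right side is nonnegative for every chart, and the inequality holds for at least half of them. So the left side is at most twice the average of the right side over all charts. Now average over $p$, using \eqref{eq:smooth} and \eqref{eq:agree}:
\[
\E\|\nabla PF\|\le C\sqrt{\log D}\,\cC_1(f)+CD^6\cC_2(f).
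\]
Finally, Lemma~\ref{lem:cheeger} applied to $PF$ gives
\[
\E_{A,B\sim\nu}|f(A)-f(B)|\le2\cC_2(f)+2\,\E|F-PF|+\frac{C}{\sqrt D}\,\E\|\nabla PF\|.
\]
Substituting the two previous bounds proves the lemma.
\end{proof}

\subsection{Final proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We make the demands uniform by taking copies. Replace each $A\in V$ by $n_A=1+\lfloor D|V|\nu(A)\rfloor$ copies, all with the vector $U_A$. Put the capacity $c_{AB}$ between one copy of $A$ and one copy of $B$. Join any two copies of the same vertex with capacity $D$. Add self-loops to make the graph regular. The bound \eqref{eq:cost} still holds.

\emph{Size and orthogonality.} Let $d$ be the degree of $\pi$. The $d$ lifts of a pair in $V_0$ have the same mass under $\nu$, and so the same number of copies. At most one of them lies within $d_\infty$-distance $1$ of any given point. So each vector is orthogonal to all but at most $n/d\le n/r$ vectors. Also
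\[
D|V|\le n\le(D+1)\,d\,|V_0|\le rD^{CD}.
\]

\emph{Value.} Since $r\ge2$, the average of $\|U_u-U_v\|^2$ over independent uniform $u,v$ is at least $1$. By \eqref{eq:cost}, $\val(U)\le(C\log D)/n$.

\emph{Cuts.} Let $f$ be the indicator of a set $S$. We claim that
\begin{equation}\label{eq:final}
\frac{2|S||\bar S|}{n^2}=\E_{u,v}|f(u)-f(v)|\le C\sqrt{\frac{\log D}{D}}\;E(S,\bar S).
\end{equation}
This is clear if $S$ separates two copies of a vertex. Otherwise $f$ is a function on $V$, and $E(S,\bar S)=\cC(f)$. A uniform $u$ is a copy of $A$ with probability at most $\nu(A)+1/(D|V|)$. Therefore
\[
\E_{u,v}|f(u)-f(v)|\le2\,\E_{u,\,B\sim\nu}|f(u)-f(B)|\le2\,\E_{A,B\sim\nu}|f(A)-f(B)|+\frac2D\,\cC_3(f),
\]
and Lemma~\ref{lem:sound} gives \eqref{eq:final}.

Thus $\phi_{sparsest}\ge(c/n)\sqrt{D/\log D}$. In particular the graph is connected, and
\[
\frac{\phi_{sparsest}}{\val(U)}\ge\frac{c\sqrt D}{(\log D)^{3/2}}.
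\]
Let $D$ be the least power of two above $C'\alpha^2\log^3\alpha$, for a large absolute constant $C'$. Then the ratio is at least $\alpha$, and $D\log D=O(\alpha^2\log^4\alpha)$.
\end{proof}

\section{Small-set Expander Flows}\label{sec:flows}

For a multicommodity flow $\mathcal F$ with symmetric demands $\delta_{uv}$, let $\lambda_t(\mathcal F)$ be the $t$th smallest eigenvalue of the Laplacian of its demand graph. The flow-based algorithms of~\cite{AGS} take time exponential in $t$. They need a flow that is routable in $G$ and has $\lambda_t(\mathcal F)$ larger than $\phi_{sparsest}$.

\begin{theorem}\label{thm:flows}
In the graph of Theorem~\ref{thm:main}, every routable flow satisfies $\lambda_t(\mathcal F)\le2\phi_{sparsest}/\alpha$ for all $t\le r/2$.
\end{theorem}
\begin{proof}
The triangle inequalities along the flow paths give
\[
\sum_{u<v}\delta_{uv}\|U_u-U_v\|^2\le\sum_{u<v}c_{uv}\|U_u-U_v\|^2\le n\cdot\val(U).
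\]
The left side is the trace of the product of the demand Laplacian and the Gram matrix of $U$. The Gram matrix has trace $n$ and norm at most $n/r$. So the left side is at least $\lambda_t(\mathcal F)\,(n-tn/r)\ge n\lambda_t(\mathcal F)/2$. Hence $\lambda_t(\mathcal F)\le2\val(U)$.
\end{proof}

\begin{corollary}
For every $0<\eps\le1/2$ there are arbitrarily large graphs with the following two properties.
\begin{enumerate}
\item Every set of at most $n/4$ vertices has sparsity at least $\frac{c\sqrt{\eps\log n}}{(\log\log n)^2}\,\phi_{sparsest}$.
\item Every routable flow has $\lambda_t(\mathcal F)\le\phi_{sparsest}/2$ for all $t\le n^{1-\eps}/4$.
\end{enumerate}
\end{corollary}
\begin{proof}
Take a graph from Corollary~\ref{cor:main}, with sparsest cut $\phi$ and gap $\alpha\ge4$. Join two copies of it by a perfect matching of capacity $2\phi/\alpha$, and give matched vertices the same vector. This changes neither the value of the solution nor its orthogonality parameter.

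The cut between the two copies has sparsity $4\phi/\alpha$. No cut is sparser. To see this, use
\[
|f(u,b)-f(v,b')|\le|f(u,b)-f(v,b)|+|f(v,b)-f(v,b')|,
\]
and charge the two terms to the two kinds of edges.

A set of at most $n/4$ vertices contains at most half of each copy, so its sparsity is at least $\phi/2$. This gives item 1. The proof of Theorem~\ref{thm:flows} gives $\lambda_t(\mathcal F)\le2\val(U)\le2\phi/\alpha$, which is item 2.
\end{proof}

\section{Conclusions}

Up to powers of $\log\log$, the trade-off $\sqrt{\log(n/r)}$ is all that low correlation and the triangle inequality can give. A subexponential algorithm with a better exponent would have to use something else, such as higher moments of the conditioned solution. Whether $n^\eps$ levels of the Lasserre hierarchy have a smaller gap remains open.

The remaining $\log\log$ factor may not be entirely an artifact. Our construction spends $\Theta(\log D)$ bits on each hyperbolic factor, and we see no way to avoid this. That suggests the following, which we have not been able to prove.

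\medskip
\noindent{\bf Conjecture:} {\em For every fixed $\eps>0$, an $n^\eps$-orthogonal solution can be rounded with loss $o(\sqrt{\log n})$.}

\appendix

\section{Constructing the Charts}\label{app:charts}

We prove Lemma~\ref{lem:charts}. Everything here takes place on $M_0$. Let
\[
g_{a,i}(x)=\ip{\gamma_{a,i}}{v_x}+o_{a,i},
\]
where the $\gamma_{a,i}$ are Gaussian white noises on $M_0$, the offsets $o_{a,i}$ are uniform in $[0,s)$, and all are independent. These functions are almost surely smooth. We show that each item holds with probability tending to $1$ as $D\to\infty$.

A ball of radius at most $1$ in $M_0$ has at least the volume of the Euclidean ball of the same radius. By Lemma~\ref{lem:covers}, $M_0$ therefore has $\delta$-dense sets of size $(D/\delta)^{CD}$ for $\delta\le1$. Fix $N$ of this kind with $\delta=D^{-60}$, so that $\log|N|=O(D\log D)$.

\subsection{Gradients: items 1 and 2}

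Use the product of normal coordinates around a point $p$. The vector $v_x$ is a tensor product of unit vectors, one for each factor. So within $d_\infty$-distance $1$ of $p$, its partial derivatives of order at most two have norm $O(1)$. First derivatives in different factors are orthogonal, because each factor has constant norm. Hence $\|dv(\xi)\|\le C\|\xi\|$.

Let $\xi$ be a unit vector at $p$ and let $d_\infty(p,y)\le\sigma$. In these coordinates $X_\xi(y)$ is within $C\sigma$ of $\xi$. Therefore
\begin{equation}\label{eq:close}
\|X_\xi(y)\|\le2,\qquad\|dv(X_\xi(y))-dv(\xi)\|\le CD^2\sigma\le D^{-2}.
\end{equation}

Let $\cT$ be the set of all $dv(\xi)$ with $\xi$ a tangent vector of length at most $2$. By the derivative bounds, it has $2^{-j}$-nets $\cT_j$ with $\log|\cT_j|\le CD(\log D+j)$. By a union bound, with probability at least $1-e^{-D}$ a white noise $\gamma$ satisfies
\[
|\ip\gamma{e-e'}|\le C\sqrt{D(\log D+j)}\,\|e-e'\|\quad\text{for all $j\ge0$ and } e,e'\in\cT_j\cup\cT_{j+1}.
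\]
Summing along chains of successively finer approximations gives, for large $D$,
\begin{equation}\label{eq:holder}
|\ip\gamma{e-e'}|\le D\,\|e-e'\|^{1/2}\quad\text{for all } e,e'\in\cT.
\end{equation}
With high probability this holds for all $D^3m$ noises. Taking $e'=0$ gives the gradient bound in item 1. The claim about fractional parts holds almost surely, by Fubini's theorem applied to the offsets.

Now fix a $D^{-2}$-net of $\cT$, of size $e^{O(D\log D)}$. For a net vector $e$, a chart satisfies $\max_i|\ip{\gamma_{a,i}}{e}|\le C\sqrt{\log D}$ with probability at least $3/4$. By Hoeffding's inequality, at least half of the charts do so except with probability $e^{-D^3/8}$. Take a union bound over the net. Item 2 follows by choosing $e$ near $dv(\xi)$ and applying \eqref{eq:close} and \eqref{eq:holder}.

\subsection{Empirical averages: item 3}

Each difference $g_{a,i}(y)-g_{a,i}(x)$ is Gaussian with variance $\rho(x,y)^2$. It exceeds $D\rho(x,y)$ in absolute value with probability at most $2e^{-D^2/2}$.

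Gaussian integration by parts gives
\[
\E\big[\ip\gamma e\sin(\omega\ip\gamma{e'})\big]=\omega\ip e{e'}\,e^{-\omega^2\|e'\|^2/2}.
\]
Take $e=v_y-v_x$ and $e'=v_w-v_x$, so that $\|e'\|^2/2=1-\kappa(x,w)$, and integrate against $d\omega/\omega$. This shows that each summand in item 3 has mean $h(\kappa(x,w))\ip{e}{e'}$. The summands are independent. They are subgaussian with parameter $O(\rho(x,y))$, because $|\psi|\le2$. So the stated bound fails with probability at most $2\exp(-cmD^{-6})=2e^{-cD^3}$. A union bound over the charts, the indices and $N^3$ proves item 3.

\subsection{Labels: item 4}

Let $\Theta$ be a grid of spacing $D^{-60}$ in $[0,s)$, and call the elements of $N\times\Theta$ \emph{net pairs}. Call coordinate $i$ \emph{ambiguous} for a chart $a$ and a net pair $(x,\theta)$ if $g_{a,i}(x)+\theta$ is within $D^{-58}$ of $s\mathbb Z$. The coordinates are ambiguous independently, each with probability at most $m^{-2}$. So more than $D\log D$ of them are ambiguous with probability at most $m^{-D\log D}$. With high probability this happens for no chart and no net pair.

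By item 1, the label of any $(x,\theta)$ can differ from that of the nearest net pair only in ambiguous coordinates. Each of those has two possible values. This bounds the number of labels by $|N||\Theta|\,2^{D\log D}\le D^{CD}$.

It also shows that passing to the nearest net pair changes a label by at most $sD^2$ in $\ell_1$. The same move changes $v_x$ by at most $CD^{-60}\le s/m$. So it suffices to prove, for net pairs, that
\begin{equation}\label{eq:hamming}
\|z_a(x,\theta)-z_a(y,\theta')\|_1\ge \frac{m\rho}{20}-sD^3,\qquad\text{where }\rho=\rho(x,y).
\end{equation}

We may assume $m\rho\ge sD^3$. Put $L=\lceil\rho/s\rceil$ and
\[
\Delta_i=g_{a,i}(x)+\theta-g_{a,i}(y)-\theta',\qquad
Q_i=\min\big\{L,\ |z_a(x,\theta)_i-z_a(y,\theta')_i|/s\big\}.
\]
Condition on the noise. Over the random offset, the difference of the $i$th label coordinates has mean $\Delta_i$, and it takes one of the two multiples of $s$ adjacent to $\Delta_i$. So the conditional mean of $Q_i$ is $\min\{L,|\Delta_i|/s\}$.

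The variable $\Delta_i$ is Gaussian with variance $\rho^2$, so $|\Delta_i|\ge\rho$ with probability at least $1/10$. Hence $\E Q_i\ge\rho/(10s)$. The $Q_i$ are independent and lie in $[0,L]$. By the Chernoff bound, $\sum_iQ_i\ge m\rho/(20s)$ except with probability
\[
\exp\big(-cm\rho/(sL)\big)\le e^{-cD^3}.
\]
A union bound over the charts and the net pairs proves \eqref{eq:hamming}, and with it Lemma~\ref{lem:charts}. \qed

\end{document}
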